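\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\St}{\mathcal{P}^1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Non-negative curvature on non-homogeneous\\ isoparametric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Homogeneous isoparametric hypersurfaces in spheres carry metrics of non-negative sectional curvature. We prove that the same is true of every closed isoparametric hypersurface in a sphere and of both its focal submanifolds. The essential case is that of the Clifford--Stiefel manifolds, a family of sphere bundles over spheres. Their metrics are obtained by inverting a quadratic diffusion matrix, and the curvature estimate follows from an invariance condition on this matrix. Infinitely many of these manifolds are not homotopy equivalent to any biquotient.
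\end{abstract}

\section{Introduction}

Isoparametric hypersurfaces, whose systematic study goes back to Cartan \cite{Cartan}, are the hypersurfaces of a round sphere with constant principal curvatures. Each belongs to a family of parallel hypersurfaces, which together with two focal submanifolds fills the sphere \cite{Munzner}. Such a family resembles the orbit decomposition of a group action, but it need not be one. Ozeki and Takeuchi \cite{OT} found non-homogeneous examples, and Ferus, Karcher and M\"unzner \cite{FKM} extended these to a construction from Clifford systems. The resulting \emph{OT--FKM families} consist of three kinds of manifolds:
\begin{itemize}
\item a focal submanifold $M_+$, also called a \emph{Clifford--Stiefel manifold} \cite{PT}, which is an $S^{l-m-1}$-bundle over $S^{l-1}$,
\item the hypersurfaces, which are diffeomorphic to $M_+\times S^m$,
\item a focal submanifold $M_-$, which is an $S^{l-1}$-bundle over $S^m$.
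\end{itemize}

Every orbit of a compact group admits a metric of non-negative sectional curvature. The problem treated here is whether the members of an arbitrary isoparametric family do so too. It comes down to the manifolds $M_+$. The closest earlier work is by Qian, Tang and Yan, who determined when the \emph{induced} metrics are non-negatively curved \cite{QTY1}, and who constructed a non-negatively curved metric on $M_+$ for $m=3$ \cite{QTY2}. Apart from this case, and those in which $M_+$ is diffeomorphic to a homogeneous space, the problem has to our knowledge remained open.

It is part of a wider question, which stems from the soul theorem of Cheeger and Gromoll \cite{CG}: which vector bundles and sphere bundles over spheres admit non-negative curvature? All bundles over $S^4$ do \cite{GZ}, and so does every vector bundle over a sphere after a trivial bundle of sufficiently large rank is added \cite{Rigas}. These results rest on the two standard constructions in the subject, namely taking quotients of compact Lie groups and gluing two disc bundles built from such quotients, see \cite{Cheeger,GKS,GZ,Ziller}. A general $M_+$ has no evident description of either kind.

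We show that every Clifford--Stiefel manifold has an explicit real analytic metric of non-negative curvature (Theorem~\ref{th:main}). This settles the problem for all isoparametric families (Theorem~\ref{th:all}). We also show that infinitely many of the manifolds $M_+$ are not homotopy equivalent to a biquotient (Theorem~\ref{th:biq}). Our results concern the sphere bundles only, and the corresponding question for the vector bundles is not decided here.

One step of the proof has a parallel in the work of Spreij and Veerman \cite{SV} on affine diffusions. They express invariance of a state space with boundary $\{\Phi=0\}$ by the linear condition $\nabla\Phi\,\theta=0$ on a polynomial diffusion matrix $\theta$. They solve this condition in terms of a few tangent vector fields, and they use it to bring $\theta$ into block form. Now $M_+$ is a level set of a quadratic map into their conical state space. Their vector fields lift along this map, and the lifts appear in a quadratic matrix $\Theta$ that satisfies the invariance condition for all level sets at once. The resulting block form shows that $\Theta$ is positive semi-definite. On the other hand, the quadratic form of $\Theta$ is the curvature of the induced metric on $M_+$ plus a term coming from rotations. A deformation of the type introduced by Cheeger \cite{Cheeger} then supplies the part of this term that is needed.

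Section~\ref{sec:def} describes the manifolds and the plan of the proof. The matrix $\Theta$ is constructed in Section~\ref{sec:inv}, and the metrics in Section~\ref{sec:curv}. Section~\ref{sec:biq} contains the comparison with biquotients. An estimate for Riemannian submersions, needed in Section~\ref{sec:curv}, is proved in Appendix~\ref{sec:app}.

\section{Definitions, strategy and notation}\label{sec:def}

\begin{definition}
Let $m\geq1$. A \emph{Clifford system} on $\R^{2l}$ consists of symmetric matrices $P_0,\ldots,P_m\in\R^{2l\times 2l}$ with
\[
P_iP_j+P_jP_i=2\delta_{ij}\Id.
\]
\end{definition}

For $c\in\R^{m+1}$ we put $P(c)=\sum_i c_iP_i$. If $c^0,\ldots,c^k$ are orthonormal and $k\geq1$, then $P(c^0),\ldots,P(c^k)$ is again a Clifford system. For a unit vector $c$, let $E_\pm(c)$ be the eigenspaces of $P(c)$ with eigenvalues $\pm1$. They are interchanged by $P(c')$ for any unit vector $c'\perp c$, so both have dimension $l$.

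Define $\phi:\R^{2l}\to\R^{m+1}$ by $\phi_i(x)=x^\top P_ix$. The vectors $P_ix$ are mutually orthogonal and have length $\|x\|$, so Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\|\phi(x)\|\leq\|x\|^2.
\end{equation}
For a unit vector $x$, equality holds if and only if $P(\phi(x))x=x$.

\begin{definition}
Suppose $l\geq m+2$. The \emph{OT--FKM family} of the Clifford system consists of the sets
\[
M_r=\{x\in\R^{2l}:\|x\|=1,\ \|\phi(x)\|=r\},\qquad 0\leq r\leq1.
\]
Its focal submanifolds are $M_+=M_0$ and $M_-=M_1$.
\end{definition}

At a point $x\in M_+$ the vectors $x,P_0x,\ldots,P_mx$ are orthonormal. Hence $M_+$ is a submanifold of dimension $2l-m-2$, and these vectors frame its normal bundle in $\R^{2l}$. Its points are the vectors $(u+v)/\sqrt2$, where $u\in E_+(e_0)$ and $v\in E_-(e_0)$ are unit vectors and
\begin{equation}\label{eq:bundle}
v\perp P_1u,\ldots,P_mu.
\end{equation}
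Projection to $u$ makes $M_+$ an $S^{l-m-1}$-bundle over $S^{l-1}$.

The metric on $M_+$ is found in three stages.
\begin{itemize}
\item We solve the invariance condition for the level sets of $(\|x\|^2,\phi(x))$, and deduce that the solution is positive semi-definite.
\item Given a tangent plane of $M_+$, we apply this to a subsystem of only two matrices, chosen according to the plane. The negative part of the curvature is then bounded in terms of a single Killing field of unit length.
\item We add squares of Killing fields to the diffusion matrix. This raises the curvature by at least the amount that was missing.
\end{itemize}

\subsection*{Notation}
Vectors are columns, gradients are rows, and $e_0,\ldots,e_m$ is the standard basis of $\R^{m+1}$. On $\R^{2l\times2l}$ we use the inner product $\langle A,B\rangle=\frac1{2l}\tr(A^\top B)$, for which orthogonal matrices have norm one. The \emph{unnormalized curvature} $\kappa(X,Y)$ of a metric is the sectional curvature of the plane through $X$ and $Y$, multiplied by the squared area of the parallelogram that they span. It is zero if $X$ and $Y$ are dependent.

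We write $\mathfrak g$ for the span of the skew-symmetric matrices $P_iP_j$ with $i<j$. These are orthonormal. Indeed, a product of two or four distinct $P_i$ anticommutes with each of its factors, and therefore has trace zero. The space $\mathfrak g$ is the Lie algebra of a compact connected group $G\subset SO(2l)$, the image of $\mathrm{Spin}(m+1)$. Conjugation by $G$ acts on the matrices $P(c)$ through the full rotation group $SO(m+1)$. In particular $\phi$ is equivariant, and $G$ preserves every $M_r$.

\section{Invariant diffusion matrices}\label{sec:inv}

In this section the Clifford system is arbitrary. By (\ref{eq:bessel}), the map
\[
\Phi(x)=\begin{pmatrix}\|x\|^2\\ \phi(x)\end{pmatrix}
\]
takes its values in the cone $\{(s,y):s\geq\|y\|\}$. A product of three distinct $P_i$ is skew-symmetric, whence
\begin{equation}\label{eq:triple}
x^\top P_kP_iP_jx=\delta_{ki}\phi_j(x)-\delta_{kj}\phi_i(x),\qquad i\neq j.
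\end{equation}

The affine vector fields tangent to the boundary of this cone are determined in \cite[Section~5.2]{SV}. They are spanned by the columns of
\[
\zeta(s,y)=\begin{pmatrix}s&y^\top\\ y&s\Id\end{pmatrix}
\]
and by the rotation fields $y_je_i-y_ie_j$. All of them lift to linear fields on $\R^{2l}$. The derivative $\nabla\Phi(x)$ maps $x,P_0x,\ldots,P_mx$ to twice the columns of $\zeta(\Phi(x))$, and by (\ref{eq:triple}) it maps $P_iP_jx$ to twice a rotation field. From the two kinds of lifts we form the symmetric matrices
\[
S(x)=\sum_{i}\bigl(\phi_i(x)P_i-(P_ix)(P_ix)^\top\bigr),\qquad
T(x)=\sum_{i<j}(P_iP_jx)(P_iP_jx)^\top,
\]
and we look for a diffusion matrix among the combinations
\[
\Theta_{a,b}(x)=\|x\|^2\Id-xx^\top+aS(x)+bT(x),\qquad a,b\in\R.
\]

\begin{prop}\label{prop:inv}
The matrix $\Theta=\Theta_{1,1}$ satisfies
\begin{equation}\label{eq:inv}
\nabla\Phi(x)\Theta(x)=0\quad\text{for all }x\in\R^{2l}.
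\end{equation}
If $l\geq m+2$, then no other $\Theta_{a,b}$ has this property.
\end{prop}

\begin{proof}
The rows of $\nabla\Phi(x)$ are $2x^\top$ and $2(P_kx)^\top$. We have $S(x)x=0$ and $T(x)x=0$, so $\Theta_{a,b}(x)x=0$. Put $w_k=\sum_{i\neq k}\phi_i(x)P_iP_kx$. Then
\[
S(x)P_kx=\phi_k(x)x+w_k-\|x\|^2P_kx,
\]
while (\ref{eq:triple}) gives
\[
T(x)P_kx=\sum_{j>k}\phi_j(x)P_kP_jx-\sum_{i<k}\phi_i(x)P_iP_kx=-w_k.
\]
Consequently
\[
\Theta_{a,b}(x)P_kx=(1-a)\bigl(\|x\|^2P_kx-\phi_k(x)x\bigr)+(a-b)w_k.
\]
This vanishes for $a=b=1$. Conversely, suppose it vanishes identically. Taking $x\in M_+$ gives $a=1$. Taking $k=1$ and a unit vector $x\in E_+(e_0)$ then gives $b=a$.
\end{proof}

The matrix $S(x)$ is indefinite in general, so the sign of $\Theta(x)$ is not apparent from its definition. It is determined by (\ref{eq:inv}).

\begin{prop}\label{prop:psd}
The matrix $\Theta(x)$ is positive semi-definite for all $x\in\R^{2l}$.
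\end{prop}

\begin{proof}
Let $N$ be the span of $x,P_0x,\ldots,P_mx$. By (\ref{eq:inv}) and symmetry, $\Theta(x)$ is block-diagonal with respect to $N\oplus N^\perp$, and its first block is zero. For $v\in N^\perp$ the negative squares drop out, and we are left with
\[
v^\top\Theta(x)v=\|x\|^2\|v\|^2+\phi(x)^\top\phi(v)+v^\top T(x)v.
\]
The last term is a sum of squares. The sum of the first two is non-negative by (\ref{eq:bessel}) and the Cauchy--Schwarz inequality.
\end{proof}

\section{Non-negative curvature}\label{sec:curv}

\subsection{Clifford--Stiefel manifolds}

From now on $l\geq m+2$. Let $x\in M_+$, and let $\Pi(x)$ be the orthogonal projection onto $T_xM_+$. Since $\phi(x)=0$, we have $\Theta(x)=\Pi(x)+T(x)$. By (\ref{eq:triple}) the vectors $P_iP_jx$ are tangent to $M_+$, so on this level set the coefficient of $T$ can be changed without violating (\ref{eq:inv}). For $t\geq0$ we put
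\begin{equation}\label{eq:theta}
\theta_t(x)=\Pi(x)+tT(x)
=\Id-xx^\top-\sum_i(P_ix)(P_ix)^\top+t\sum_{i<j}(P_iP_jx)(P_iP_jx)^\top.
\end{equation}
This matrix preserves $T_xM_+$ and is positive definite on it. Its inverse on $T_xM_+$ is a real analytic metric $g_t$, characterized by
\begin{equation}\label{eq:metric}
g_t(\theta_tX,\theta_tY)=X^\top\theta_tY,\qquad X,Y\in T_xM_+.
\end{equation}
Thus $g_0$ is the induced metric. Let $\kappa_t$ be the unnormalized curvature of $g_t$.

\begin{lemma}\label{lem:gauss}
For $X,Y\in T_xM_+$, define a quadratic form on $\R^{m+1}$ by
\[
D(c)=\bigl(X^\top P(c)X\bigr)\bigl(Y^\top P(c)Y\bigr)-\bigl(X^\top P(c)Y\bigr)^2.
\]
Then
\begin{equation}\label{eq:gauss}
\kappa_0(X,Y)=\|X\|^2\|Y\|^2-(X^\top Y)^2+\tr D
=Y^\top\bigl(\Theta(X)-T(X)\bigr)Y.
\end{equation}
\end{lemma}

\begin{proof}
The orthonormal normal fields $x$ and $P_ix$ have derivatives $X$ and $P_iX$ in the direction $X$. So the components of the second fundamental form of $M_+$ in $\R^{2l}$ are $-X^\top Y$ and $-X^\top P_iY$. The first equality is now the Gauss equation. The second holds because $Y^\top S(X)Y=\sum_iD(e_i)$.
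\end{proof}

Proposition~\ref{prop:psd} thus gives $\kappa_0(X,Y)\geq-Y^\top T(X)Y$. This bound involves all $\binom{m+1}{2}$ rotations. The next result shows that one is enough, provided it is adapted to the plane.

\begin{prop}\label{prop:one}
For all $X,Y\in T_xM_+$ there is an orthogonal matrix $Z\in\mathfrak g$ such that
\[
\kappa_0(X,Y)+(Y^\top ZX)^2\geq0.
\]
\end{prop}

\begin{proof}
The form $D$ is non-negative on the subspace defined by the two linear equations
\[
X^\top P(c)X=Y^\top P(c)Y,\qquad X^\top P(c)Y=0.
\]
Hence it has at most two negative eigenvalues. Choose an orthonormal eigenbasis $c^0,\ldots,c^m$ with $D(c^i)\geq0$ for $i\geq2$, and put
\[
Z=P(c^0)P(c^1)=\sum_{i<j}(c^0_ic^1_j-c^0_jc^1_i)P_iP_j.
\]
This is an orthogonal matrix in $\mathfrak g$. Let $\Theta'$ be the matrix of Proposition~\ref{prop:inv} for the Clifford system $P(c^0),P(c^1)$. By Lemma~\ref{lem:gauss},
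\begin{align*}
\kappa_0(X,Y)+(Y^\top ZX)^2
&\geq\|X\|^2\|Y\|^2-(X^\top Y)^2+D(c^0)+D(c^1)+(Y^\top ZX)^2\\
&=Y^\top\Theta'(X)Y.
\end{align*}
The right-hand side is non-negative by Proposition~\ref{prop:psd}.
\end{proof}

\begin{theorem}\label{th:main}
Let $P_0,\ldots,P_m$ be any Clifford system on $\R^{2l}$ with $l\geq m+2$. For every $t\geq2$, the metric $g_t$ on $M_+$ has non-negative sectional curvature. If $t>2$ and $l\geq m+3$, then it also has positive Ricci curvature.
\end{theorem}

\begin{proof}
Let $X,Y\in T_xM_+$. Take $Z$ from Proposition~\ref{prop:one} and write $\gamma=Y^\top ZX$. Since $Z$ is orthogonal, $\|Z\|=1$ and $\|Zx\|=1$. We apply Proposition~\ref{prop:cheeger} to the group $G$ and the orthonormal basis $(P_iP_j)_{i<j}$ of $\mathfrak g$. This yields
\begin{equation}\label{eq:final}
\kappa_t(\theta_tX,\theta_tY)\geq\kappa_0(X,Y)+\frac{3t}{t+4}\gamma^2
=\bigl(\kappa_0(X,Y)+\gamma^2\bigr)+\frac{2(t-2)}{t+4}\gamma^2.
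\end{equation}
For $t\geq2$ both terms on the right are non-negative. As $\theta_t$ is invertible on $T_xM_+$, this proves the first assertion.

Let $t>2$, and suppose that the Ricci curvature of $g_t$ vanishes in the direction $\theta_tX$, where $\|X\|=1$. Then $\kappa_t(\theta_tX,\theta_tY)=0$ for every tangent vector $Y$. Both terms on the right of (\ref{eq:final}) must vanish, so $\kappa_0(X,Y)=0$ for every $Y$. Note that
\[
\tr(\Pi P_i)=\tr P_i-x^\top P_ix-\sum_jx^\top P_jP_iP_jx=0,
\]
because $P_jP_iP_j=\pm P_i$. Summing (\ref{eq:gauss}) over a $g_0$-orthonormal basis of vectors $Y$, we obtain
\[
0=(2l-m-3)-\sum_i\|\Pi P_iX\|^2\geq2(l-m-2).
\]
This is impossible when $l\geq m+3$.
\end{proof}

\begin{remark}
The induced metric cannot be used instead. If $l>2m+4$, a dimension count gives a unit vector $X\in E_+(e_0)$ such that both $X$ and $Y=P_1X$ are tangent at $x$. For this orthonormal pair we have $D(e_0)=D(e_1)=-1$ and $D(e_i)=0$ for $i\geq2$. So $g_0$ has a plane of curvature $-1$ at every point.
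\end{remark}

\begin{example}
Let $\mathbb A$ be the reals, the complex numbers, the quaternions or the octonions, and let $m=\dim\mathbb A$. A Clifford system on $\mathbb A^k\times\mathbb A^k$ is given by
\[
P(s,a)(u,v)=(su+av,\ \bar au-sv),\qquad (s,a)\in\R\times\mathbb A.
\]
Up to scale, $M_+$ is the set of pairs of unit vectors with $\sum_ju_j\bar v_j=0$. In the three associative cases this is a classical Stiefel manifold. For $m=8$ it is the octonionic Stiefel manifold of two-frames studied by James \cite{James}, which therefore admits non-negative curvature for every $k\geq2$.
\end{example}

\subsection{General isoparametric families}

We use the classification of isoparametric hypersurfaces, which is the combined result of \cite{Cartan,Munzner,DN,Miyaoka,CCJ,Immervoll} and the series of papers ending with \cite{Chi}. It states that an isoparametric family in a round sphere either consists of the orbits of a compact group of isometries, or is congruent to an OT--FKM family.

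\begin{theorem}\label{th:all}
Every closed isoparametric hypersurface in a round sphere admits a metric of non-negative sectional curvature, and so do its focal submanifolds.
\end{theorem}

\begin{proof}
Compact Lie groups with bi-invariant metrics have non-negative curvature, and this property passes to quotients by free isometric actions of compact groups \cite{ONeill}. This covers the homogeneous families. For an OT--FKM family, the manifold $M_+$ is covered by Theorem~\ref{th:main}. For the other members we recall their standard descriptions.

Let $0<r<1$, and write $r=\sin2s$ with $0<s<\pi/4$. For $x\in M_+$ and $c\in S^m$ put
\[
y=(\cos s\,\Id+\sin s\,P(c))x.
\]
Since $P(c)P_iP(c)=2c_iP(c)-P_i$, we have $\|y\|=1$ and $\phi(y)=rc$. The map $(x,c)\mapsto y$ from $M_+\times S^m$ to $M_r$ has the smooth inverse
\[
c=\phi(y)/r,\qquad x=(\cos2s)^{-1}(\cos s\,\Id-\sin s\,P(c))y.
\]
So $M_r$ carries the product of $g_2$ and a round metric.

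Finally, $\phi:M_-\to S^m$ is $G$-equivariant, and its fibre over $e_0$ is the unit sphere $S^{l-1}$ of $E_+(e_0)$. If $G_0$ is the stabilizer of $e_0$, then $M_-$ is the quotient of $G\times S^{l-1}$ by the free isometric action $k\cdot(h,u)=(hk^{-1},ku)$ of $G_0$.
\end{proof}

\begin{cor}
Every compact connected isoparametric submanifold of a Euclidean space, of any codimension, admits a metric of non-negative sectional curvature. The same holds for its focal manifolds.
\end{cor}

\begin{proof}
By Terng \cite{Terng}, the family of parallel and focal manifolds splits as a product of irreducible families and a Euclidean space foliated by points. An irreducible family of codimension one consists of concentric spheres. One of codimension two is the cone over an isoparametric family of hypersurfaces in a sphere. One of codimension at least three consists of the orbits of a compact group, by Thorbergsson's theorem \cite{Thorbergsson}. Now apply Theorem~\ref{th:all} and take products.
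\end{proof}

\section{Comparison with biquotients}\label{sec:biq}

A \emph{biquotient} is a quotient $K/H$ of a compact Lie group $K$ by a compact group $H$ that acts freely by two-sided translations. Homogeneous spaces are a special case. We show that Theorem~\ref{th:main} leads outside this class, even up to homotopy. For earlier results on the topology of $M_+$ see Wang \cite{Wang} and \cite{QTY1}, and for the comparison with homogeneous spaces see Kramer \cite{Kramer}.

Throughout this section $p\geq7$ is a prime, and we assume
\begin{equation}\label{eq:ass}
m=2(p-1),\qquad P_0P_1\cdots P_m=\pm\Id,\qquad p\nmid l.
\end{equation}
For $m$ divisible by four, an irreducible Clifford system satisfies the second condition. It has $l=2^{m/2}$ if $m\equiv4 \bmod 8$, and $l=2^{m/2-1}$ if $m\equiv0\bmod8$, see \cite{FKM}. So (\ref{eq:ass}) holds for the sum of $k$ copies of an irreducible system whenever $p\nmid k$. Moreover, (\ref{eq:ass}) implies $l\geq64$ and $l\geq2^{p-2}>4p$. We put
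\[
d_1=(l-m)/2,\qquad d_2=l/2=d_1+p-1.
\]
By the Gysin sequence of the bundle (\ref{eq:bundle}), the ring $H^*(M_+;\Z)$ is an exterior algebra on classes $a_1,a_2$ of degrees $2d_1-1$ and $2d_2-1$. These degrees differ by $m$, which is the degree of the Steenrod operation $\St$ modulo $p$.

\begin{lemma}\label{lem:steenrod}
Modulo $p$, the class $\St a_1$ is a non-zero multiple of $a_2$.
\end{lemma}

\begin{proof}
We use coefficients in $\F_p$. The complement of $M_+$ in $S^{2l-1}$ deformation retracts onto $M_-$, by normalizing $(\Id+\tau P(c))y$ for $0\leq\tau\leq1$, where $c=\phi(y)/\|\phi(y)\|$. The normal bundle of $M_+$ in the sphere is trivial of rank $m+1$. So for $0<j<2l-m-2$ there are isomorphisms
\[
H^j(M_+)\cong H^{j+m+1}(S^{2l-1},S^{2l-1}\setminus M_+)\cong H^{j+m}(M_-),
\]
and they commute with $\St$.

Next, $M_-$ is the unit sphere bundle of the rank $l$ bundle $\xi$ over $S^m$ with fibres $E_+(c)$. In degrees above $m$, the connecting homomorphism identifies its cohomology with that of the Thom space of $\xi$. In this way $a_1$ corresponds to the Thom class $U$, up to sign. It remains to show that $\St U\neq0$.

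We have $\St U=q_1(\xi)U$, where the Wu class $q_1(\xi)$ is the reduction of $\sum_ix_i^{p-1}$ and $\pm x_i$ are the Chern roots of $\xi\otimes\C$, see \cite[\S19]{MS}. Thus
\[
2q_1(\xi)[S^m]\equiv(p-1)!\;\mathrm{ch}(\xi\otimes\C)[S^m]\pmod p.
\]
Since $P_0\cdots P_m$ is scalar, $\C^{2l}$ is a sum of $2l/2^{p-1}$ copies of a single irreducible complex Clifford module. The bundle of positive eigenspaces of such a module gives a generator of $\widetilde K(S^m)$ by \cite{ABS}, so its Chern character takes the value $\pm1$ on $[S^m]$. Hence $\mathrm{ch}(\xi\otimes\C)[S^m]=\pm2l/2^{p-1}$, which is prime to $p$.
\end{proof}

The \emph{degrees} of a compact connected group $K$ are the numbers $d$, counted with multiplicity $\dim\pi_{2d-1}(K)\otimes\Q$. For the classical types they are
\[
A_n:\ 2,3,\ldots,n+1;\qquad B_n,C_n:\ 2,4,\ldots,2n;\qquad D_n:\ 2,4,\ldots,2n-2,\,n.
\]
For the exceptional groups they are at most $30$. A simple factor $K_1$ of $K$ \emph{contributes} the degree $d$ to $K/H$ if the orbit map $H\to K_1$ is not surjective on $\pi_{2d-1}\otimes\Q$. We need the following part of Totaro's results.

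\begin{prop}[{\cite[Section~3 and Theorem~4.8]{Totaro}}]\label{prop:totaro}
A simply connected biquotient can be written as $K/H$, with $K$ simply connected and $H$ connected, so that each simple factor $K_1$ of $K$ satisfies one of the following.
\begin{enumerate}
\item[(i)] It contributes its largest or its second largest degree.
\item[(ii)] It is $\mathrm{Spin}(2n)$, it contributes the degree $n$, and a simple factor $\mathrm{Spin}(2n-1)$ of $H$ acts on exactly one side of it by the standard inclusion.
\end{enumerate}
\end{prop}

\begin{theorem}\label{th:biq}
Under (\ref{eq:ass}), the non-negatively curved manifold $M_+$ is not homotopy equivalent to any biquotient.
\end{theorem}

\begin{proof}
Suppose that $N=K/H$ is homotopy equivalent to $M_+$. Write it as in Proposition~\ref{prop:totaro}, and let $\rho:K\to N$ be the projection. Since $N$ is $4$-connected, $H$ is simply connected and has as many simple factors as $K$. The rational homotopy of $N$ has one generator in each of the dimensions $2d_1-1$ and $2d_2-1$, and no others. So the sequence
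\begin{equation}\label{eq:exact}
0\to\pi_*(H)\otimes\Q\to\pi_*(K)\otimes\Q\to\pi_*(N)\otimes\Q\to0
\end{equation}
is exact. In particular, the degrees of $K$ are those of $H$ together with $d_1$ and $d_2$.

\emph{Step 1. The group $K$ is not simple.}
Suppose it is. As $d_2\geq32$, it is classical of rank $n\geq16$, and $H$ is classical of rank $n-2$. If $K$ has type $A$, then so has $H$, since its degrees are at most $n+1$. Otherwise $K$ has at most one odd degree, so $H$ is not of type $A$. Nor is it of type $D$, because the degree $n-2$ would then occur more often in $H$ than in $K$. Hence $(d_1,d_2)$ is one of
\[
(n,n+1),\qquad(2n-2,2n),\qquad(n,2n-2).
\]
The first two contradict $p\geq7$, and the third contradicts $l>4p$.

\emph{Step 2. The class $\rho^*a_2$ is indecomposable modulo $p$.}
Because $p\geq7$, the cohomology of $K$ and of $H$ has no $p$-torsion \cite{Borel}. With coefficients in $\Z_{(p)}$ or $\F_p$, it is an exterior algebra with one generator for each degree. We write $Q(K)$ and $Q(H)$ for the modules of indecomposables. Over $\F_p$ we have
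\[
\dim H^*(K)=2^{\rank K}=\dim H^*(N)\cdot\dim H^*(H),
\]
so the Serre spectral sequence of $\rho$ collapses. Therefore $H^*(H)$ is the quotient of $H^*(K)$ by the ideal generated by $\rho^*a_1$ and $\rho^*a_2$. Since $\dim Q(K)=\dim Q(H)+2$, both classes are non-zero in $Q(K)$.

\emph{Step 3. The class $\St\rho^*a_1$ is decomposable.}
The space $Q(K;\Q)$ is dual to $\pi_*(K)\otimes\Q$. By (\ref{eq:exact}), the kernel of $Q(K;\Q)\to Q(H;\Q)$ is spanned by $\rho^*a_1$ and $\rho^*a_2$. Proposition~\ref{prop:totaro} provides, for each simple factor of $K$, a non-zero homogeneous element of this kernel in the summand belonging to that factor. In view of Step~1 there are exactly two factors, and for one of them, say $K_1$, the degree in Proposition~\ref{prop:totaro} is $d_1$. As $Q(K;\Z_{(p)})$ is torsion-free, the class of $\rho^*a_1$ lies in $Q(K_1;\Z_{(p)})$.

By the Cartan formula, $\St$ acts on $Q(K;\F_p)$, and it preserves $Q(K_1;\F_p)$. In case (i), $d_2$ is not a degree of $K_1$: it exceeds $30$, and the two largest degrees of a classical group differ by at most two. So $\St\rho^*a_1$ vanishes in $Q(K;\F_p)$. In case (ii), the class of $\rho^*a_1$ lies in the kernel of
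\[
Q(\mathrm{Spin}(2d_1);\Z_{(p)})\to Q(\mathrm{Spin}(2d_1-1);\Z_{(p)}).
\]
This kernel is generated by the class pulled back from the quotient $S^{2d_1-1}$, on which $\St$ vanishes as well.

Steps 2 and 3 together contradict Lemma~\ref{lem:steenrod}.
\end{proof}

\begin{example}
The smallest case of (\ref{eq:ass}) is $p=7$, $m=12$, $l=64$. It gives an $S^{51}$-bundle over $S^{63}$ that has non-negative sectional curvature and positive Ricci curvature, and that is not homotopy equivalent to a biquotient.
\end{example}

\appendix
\section{Riemannian submersions}\label{sec:app}

The metrics (\ref{eq:metric}) are deformations in the sense of Cheeger \cite{Cheeger}, and the curvature of such deformations was computed by M\"uter \cite{Muter}. We derive the consequence needed above directly from O'Neill's formula. The initial metric is allowed to have negative curvature, so the value of the constant matters.

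Let $G\subset SO(n)$ be a compact group, with an $\mathrm{Ad}$-invariant inner product on its Lie algebra $\mathfrak g$ and an orthonormal basis $(Z_\alpha)$. Let $M\subset\R^n$ be a $G$-invariant submanifold with tangential projection $\Pi$. Put
\[
\theta_t(x)=\Pi(x)+t\sum_\alpha(Z_\alpha x)(Z_\alpha x)^\top,
\]
define $g_t$ as in (\ref{eq:metric}), and let $\kappa_t$ be its unnormalized curvature.

\begin{prop}\label{prop:cheeger}
Let $t>0$ and $x\in M$, and let $Z\in\mathfrak g$ satisfy $\|Z\|=\|Zx\|=1$. Then for all $X,Y\in T_xM$,
\[
\kappa_t(\theta_tX,\theta_tY)\geq\kappa_0(X,Y)+\frac{3t}{t+4}(Y^\top ZX)^2.
\]
\end{prop}

\begin{proof}
\emph{Step 1.}
Give $M\times G$ the product $\hat g$ of $g_0$ and the bi-invariant metric $t^{-1}\langle\cdot,\cdot\rangle$. The fibres of
\[
\pi:M\times G\to M,\qquad\pi(x,h)=h^{-1}x,
\]
are the orbits of the free isometric action $k\cdot(x,h)=(kx,kh)$. So $\pi$ is a Riemannian submersion for a unique metric on $M$.

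At $(x,\Id)$ the vertical vectors are $(Ax,A)$ with $A\in\mathfrak g$, and $d\pi(X,A)=X-Ax$. For $X\in T_xM$ put
\[
A_X=\sum_\alpha(X^\top Z_\alpha x)Z_\alpha,\qquad \hat X=(X,-tA_X).
\]
Then $\langle A_X,A\rangle=X^\top Ax$ for all $A\in\mathfrak g$, so $\hat X$ is horizontal. Furthermore,
\[
d\pi(\hat X)=\theta_tX,\qquad\hat g(\hat X,\hat Y)=X^\top Y+t\langle A_X,A_Y\rangle=X^\top\theta_tY.
\]
Hence the quotient metric is $g_t$. Extend $\hat X$ and $\hat Y$ to horizontal fields. O'Neill's formula \cite{ONeill}, together with the curvature of a bi-invariant metric, gives
\begin{equation}\label{eq:oneill}
\kappa_t(\theta_tX,\theta_tY)=\kappa_0(X,Y)+\frac{t^3}4\bigl\|[A_X,A_Y]\bigr\|^2
+\frac34\bigl\|[\hat X,\hat Y]^{\mathrm{vert}}\bigr\|_{\hat g}^2.
\end{equation}

\emph{Step 2.}
Write $\gamma=Y^\top ZX$ and $\beta=t\langle Z,[A_X,A_Y]\rangle$. Since $\|Z\|=1$, the second term in (\ref{eq:oneill}) is at least $t\beta^2/4$.

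For the third term we use the vertical Killing field $\hat Z(x,h)=(Zx,Zh)$, whose squared length at $(x,\Id)$ is $1+1/t$. The covariant derivative of its first component in the direction $X$ is $\Pi ZX$. That of its second component in a direction $A\in\mathfrak g$ is $\frac12[Z,A]$. As $\hat Z$ is Killing and orthogonal to $\hat X$ and $\hat Y$, we get
\[
-\hat g([\hat X,\hat Y],\hat Z)=2\hat g(\nabla_{\hat X}\hat Z,\hat Y)
=2\gamma+t\langle[Z,A_X],A_Y\rangle=2\gamma+\beta.
\]
It follows that
\[
\kappa_t(\theta_tX,\theta_tY)-\kappa_0(X,Y)\geq\frac t4\beta^2+\frac{3t}{4(1+t)}(2\gamma+\beta)^2.
\]
Apply the Cauchy--Schwarz inequality to $2\gamma=(2\gamma+\beta)-\beta$. It shows that the right-hand side is at least
\[
4\gamma^2\Bigl(\frac4t+\frac{4(1+t)}{3t}\Bigr)^{-1}=\frac{3t}{t+4}\gamma^2.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ABS} M.~F. Atiyah, R. Bott and A. Shapiro. Clifford modules. \emph{Topology} 3, suppl.~1 (1964), 3--38.

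\bibitem{Borel} A. Borel. Sous-groupes commutatifs et torsion des groupes de Lie compacts connexes. \emph{T\^ohoku Math. J.} 13 (1961), 216--240.

\bibitem{Cartan} \'E. Cartan. Sur des familles remarquables d'hypersurfaces isoparam\'etriques dans les espaces sph\'eriques. \emph{Math. Z.} 45 (1939), 335--367.

\bibitem{CCJ} T.~E. Cecil, Q.-S. Chi and G.~R. Jensen. Isoparametric hypersurfaces with four principal curvatures. \emph{Ann. of Math.} 166 (2007), 1--76.

\bibitem{Cheeger} J. Cheeger. Some examples of manifolds of nonnegative curvature. \emph{J. Differential Geom.} 8 (1973), 623--628.

\bibitem{CG} J. Cheeger and D. Gromoll. On the structure of complete manifolds of nonnegative curvature. \emph{Ann. of Math.} 96 (1972), 413--443.

\bibitem{Chi} Q.-S. Chi. Isoparametric hypersurfaces with four principal curvatures, IV. \emph{J. Differential Geom.} 115 (2020), 225--301.

\bibitem{DN} J. Dorfmeister and E. Neher. Isoparametric hypersurfaces, case $g=6$, $m=1$. \emph{Comm. Algebra} 13 (1985), 2299--2368.

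\bibitem{FKM} D. Ferus, H. Karcher and H.-F. M\"unzner. Cliffordalgebren und neue isoparametrische Hyperfl\"achen. \emph{Math. Z.} 177 (1981), 479--502.

\bibitem{GKS} S. Goette, M. Kerin and K. Shankar. Highly connected 7-manifolds and non-negative sectional curvature. \emph{Ann. of Math.} 191 (2020), 829--892.

\bibitem{GZ} K. Grove and W. Ziller. Curvature and symmetry of Milnor spheres. \emph{Ann. of Math.} 152 (2000), 331--367.

\bibitem{Immervoll} S. Immervoll. On the classification of isoparametric hypersurfaces with four distinct principal curvatures in spheres. \emph{Ann. of Math.} 168 (2008), 1011--1024.

\bibitem{James} I.~M. James. Cross-sections of Stiefel manifolds. \emph{Proc. London Math. Soc.} (3) 8 (1958), 536--547.

\bibitem{Kramer} L. Kramer. Homogeneous spaces, Tits buildings, and isoparametric hypersurfaces. \emph{Mem. Amer. Math. Soc.} 158 (2002), no.~752.

\bibitem{MS} J.~W. Milnor and J.~D. Stasheff. \emph{Characteristic Classes}. Princeton University Press, 1974.

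\bibitem{Miyaoka} R. Miyaoka. Isoparametric hypersurfaces with $(g,m)=(6,2)$. \emph{Ann. of Math.} 177 (2013), 53--110; errata, 183 (2016), 1057--1071.

\bibitem{Munzner} H.-F. M\"unzner. Isoparametrische Hyperfl\"achen in Sph\"aren, I and II. \emph{Math. Ann.} 251 (1980), 57--71, and 256 (1981), 215--232.

\bibitem{Muter} M. M\"uter. \emph{Kr\"ummungserh\"ohende Deformationen mittels Gruppenaktionen}. Thesis, Universit\"at M\"unster, 1987.

\bibitem{ONeill} B. O'Neill. The fundamental equations of a submersion. \emph{Michigan Math. J.} 13 (1966), 459--469.

\bibitem{OT} H. Ozeki and M. Takeuchi. On some types of isoparametric hypersurfaces in spheres, I. \emph{T\^ohoku Math. J.} 27 (1975), 515--559.

\bibitem{PT} U. Pinkall and G. Thorbergsson. Deformations of Dupin hypersurfaces. \emph{Proc. Amer. Math. Soc.} 107 (1989), 1037--1043.

\bibitem{QTY1} C. Qian, Z. Tang and W. Yan. Topology and curvature of isoparametric families in spheres. \emph{Commun. Math. Stat.} 11 (2023).

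\bibitem{QTY2} C. Qian, Z. Tang and W. Yan. Clifford systems, harmonic maps and metrics with nonnegative curvature. \emph{Pacific J. Math.} 320 (2022).

\bibitem{Rigas} A. Rigas. Geodesic spheres as generators of the homotopy groups of $O$, $BO$. \emph{J. Differential Geom.} 13 (1978), 527--545.

\bibitem{SV} P. Spreij and E. Veerman. Affine diffusions with non-canonical state space. \emph{Stoch. Anal. Appl.} 30 (2012), 605--641. Section numbers refer to the arXiv preprint of 2010.

\bibitem{Terng} C.-L. Terng. Isoparametric submanifolds and their Coxeter groups. \emph{J. Differential Geom.} 21 (1985), 79--107.

\bibitem{Thorbergsson} G. Thorbergsson. Isoparametric foliations and their buildings. \emph{Ann. of Math.} 133 (1991), 429--446.

\bibitem{Totaro} B. Totaro. Cheeger manifolds and the classification of biquotients. \emph{J. Differential Geom.} 61 (2002), 397--451.

\bibitem{Wang} Q.-M. Wang. On the topology of Clifford isoparametric hypersurfaces. \emph{J. Differential Geom.} 27 (1988), 55--66.

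\bibitem{Ziller} W. Ziller. Examples of Riemannian manifolds with non-negative sectional curvature. \emph{Surveys in Differential Geometry} XI, International Press, 2007, 63--102.

\end{thebibliography}
\end{document}
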